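\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\title{Multiple Point Classes of Singular Maps and Herbert's Formula in Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\imm}{\looparrowright}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tp}{\mathrm{Tp}}
\newcommand{\co}{\colon\thinspace}
\newtheorem{thmH}{Theorem (Herbert)}[section]
\newtheorem{thm}[thmH]{Theorem}
\newtheorem{prop}[thmH]{Proposition}
\newtheorem{lem}[thmH]{Lemma}
\newtheorem{defn}[thmH]{Definition}
\newtheorem{cor}[thmH]{Corollary}

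\begin{document}
\maketitle

\begin{abstract}
We extend Herbert's formula from immersions to all proper complex-oriented maps, with no condition on their singularities. The formula relates unordered multiple point classes and holds integrally in complex cobordism. A Real version holds in unoriented cobordism. For immersions these reduce to cobordism formulae of Eccles and Grant. The proof defines Euler classes on Hilbert schemes from sections which are only continuous, and then pushes the map away from a marked point. It also gives an integral formula for the coefficients, from which we deduce that Rim\'anyi's conjecture on residual polynomials holds for up to eight points and fails for nine.
\end{abstract}

\section{Introduction}

Let $f\co M\imm N$ be a self-transverse immersion of closed manifolds. The points of $N$ with at least $r$ preimages, and the points of $M$ lying over them, are the images of immersions
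\[
\psi_r(f)\co\Delta_r(f)\imm N,\qquad \mu_r(f)\co\widetilde\Delta_r(f)\imm M .
\]
Here $\Delta_r(f)$ consists of the $r$-element subsets of fibres of $f$, and $\widetilde\Delta_r(f)$ of such subsets with one element marked. Write $n_r$ and $m_r$ for the dual mod $2$ cohomology classes, and $e$ for the Euler class of the normal bundle. The following is proved in \cite{He}.
\begin{thmH}
For each $r\geq1$ one has $f^*n_r=m_{r+1}+e\cup m_r$.
\end{thmH}
Eccles and Grant \cite{EG} lifted this identity to the bordism of immersions. They deduced it in unoriented cobordism, and in complex cobordism when the normal bundle is complex.

When $f$ has singularities, points of a fibre can collide and further terms appear. Ronga \cite{Ro} treated double points, and Kleiman \cite{Kl} treated multiple points of algebraic maps of corank one. Kazarian \cite{Ka} found the general shape of the formula for generic holomorphic maps by a topological argument. The strongest result we know is that of Ohmoto \cite{Oh}, which covers all multisingularities in rational Chow groups. His formula in the target holds for every proper morphism. His formula in the source, which is the analogue of Herbert's, needs an admissibility hypothesis, and he leaves its removal open.

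In this paper we prove the source formula for multiple points with no such hypothesis and no denominators, for maps which need not be holomorphic. To each proper complex-oriented smooth map $f\co M\to N$ of real codimension $2k$, where $k\in\Z$, we attach classes $\psi_r(f)\in MU^{2kr}(N)$ and $\mu_{r+1}(f)\in MU^{2kr}(M)$. They are the usual ones for a self-transverse immersion, and they lift the classes of the multiple point loci of a generic holomorphic map. Theorem \ref{main} states that
\begin{equation}\label{intro}
f^*\psi_r(f)=\mu_{r+1}(f)+\rho_1(\nu_f)\cup\mu_r(f)+\cdots+\rho_r(\nu_f)\cup\mu_1(f),
\end{equation}
where the $\rho_j$ are universal characteristic classes of the virtual normal bundle $\nu_f$. For an immersion with complex normal bundle, $\rho_1=e$ and the later terms vanish. We also show that $\psi_r(f)$ depends only on the cobordism class of $f$ (Proposition \ref{ops}). Theorem \ref{real} is a version in $MO^*$ which covers all immersions and the real parts of proper real algebraic maps. Some structure of this kind is needed, since the classes have no homotopy invariant extension to all smooth maps (\S\ref{secreal}).

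It remains to identify the coefficients. Rim\'anyi conjectured that in cohomology the coefficients of the series $(\sum\rho_jt^j)^{-1}$ are, up to sign, the Thom polynomials of Morin singularities in codimension $k-1$. Marangell and Rim\'anyi \cite{MR} proved this for up to seven points, and it is asserted in general in the preprint \cite{BS2}. We give a formula for all the coefficients (Proposition \ref{trace}). It shows that the conjecture is true for up to eight points and false for nine (Theorem \ref{rim}).

The use of Hilbert schemes follows \cite{Kl} and \cite{Oh}; resolutions of them and cobordism operations also appear in \cite{Oh}. Our proof keeps the plan of \cite{EG}, which is to split off the marked point and apply a Cartan formula (compare also \cite{LS}). The new step is to allow continuous sections, which makes the splitting possible at a singular point. We obtain nothing in Chow groups, nor in the bordism of immersions, where singular maps do not represent classes.

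\section{Spaces of Finite Subschemes}

We first need compactified configuration spaces which are smooth and which respect disjoint unions.

\subsection{Resolutions}

The stack of finite $\C$-schemes of length $n$ is the quotient by $GL_n$ of the scheme of commutative algebra structures on $\C^n$. There is a similar stack of schemes with a marked point. In each, the reduced schemes form an open point. Let $\cF_r$ be its closure for unmarked schemes of length $r$, and $\cG_r$ its closure for marked schemes of length $r+1$. These stacks of \emph{smoothable} schemes are irreducible of dimension $0$. Disjoint union gives maps
\begin{equation}\label{union}
\cF_a\times\cF_b\to\cF_{a+b},\qquad \cG_a\times\cF_b\to\cG_{a+b},
\end{equation}
which are \'etale because idempotents lift uniquely.

\begin{lem}\label{res}
There are blow-ups $\widetilde\cF_r\to\cF_r$ and $\widetilde\cG_r\to\cG_r$, defined over $\R$ and trivial over the open points, such that $\widetilde\cF_r$ and $\widetilde\cG_r$ are smooth and pull back along (\ref{union}) to $\widetilde\cF_a\times\widetilde\cF_b$ and $\widetilde\cG_a\times\widetilde\cF_b$.
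\end{lem}
\begin{proof}
By induction on the length $n$ we choose ideal sheaves with smooth blow-ups, such that each pulls back along (\ref{union}) to the product of the ideals on the two factors. This suffices, since the blow-up of such a product is the product of the blow-ups. For $n\leq1$ take the unit ideal.

Let $\cX$ be one of the two stacks of length $n\geq2$, and $\cX^\circ$ the open substack of disconnected schemes. It is covered by the maps (\ref{union}) with both pieces non-empty, and each of these carries a product ideal. An overlap of two of them parametrises schemes divided into four pieces, and there both ideals equal the product of the four ideals. They therefore descend to an ideal on $\cX^\circ$ with smooth blow-up. Let $\cJ$ be its largest coherent extension to $\cX$, and $p$ the blow-up of $\cJ$.

Now apply Hironaka's theorem in its functorial form \cite[Theorem 3.36]{Ko}: a variety is resolved by a sequence of blow-ups with centres over its singular locus, compatibly with smooth morphisms and field extensions. This applies to quotient stacks, and changes nothing over $\cX^\circ$. If $\mathcal K$ is an ideal on the source of $p$, trivial over $\cX^\circ$, then for large $d$ the ideal $\cJ\cdot p_*(\mathcal K\cJ^{d-1})$ has the same blow-up as $\mathcal K$. Repeating this, the resolution is the blow-up of one ideal on $\cX$, which restricts on $\cX^\circ$ to a power $\cJ^d$. We may take the same $d$ for both stacks. Finally replace the earlier ideals by their $d$-th powers, which does not alter their blow-ups. Reduced schemes of length $n\geq2$ lie in $\cX^\circ$, so all the ideals are trivial at the open points.
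\end{proof}
We fix these resolutions from now on.

\subsection{Families}

A \emph{family} of fibre dimension $m$ over a smooth manifold $B$ is a submersion $P\to B$ with charts in $B\times\C^m$ whose transition maps are smooth and fibrewise holomorphic. A local diffeomorphism is a family with $m=0$. Write $T_P$ for the vertical tangent bundle. A subset of $P$ is \emph{$B$-proper} if its projection to $B$ is proper.

Every family has a \emph{logarithm}. This is a smooth function $\lambda(y,y')\in (T_P)_y$, defined near the diagonal of $P\times_BP$, such that $\lambda(y,-)$ is a holomorphic chart on the fibre, vanishing at $y$ with derivative the identity. One patches local choices by a partition of unity in $y$ and shrinks the domain.

Let $P^{[r]}$ be the space of subschemes $Z$ of length $r$ in fibres of $P$, together with a point of $\widetilde\cF_r$ over $Z$. Given a smooth section $\sigma$ of $P$, let $P^{[r]}_\sigma$ be the space of subschemes of length $r+1$ containing $\sigma(b)$, marked at that point, together with a point of $\widetilde\cG_r$ over them. We denote points of either space by $Z$, and write $|Z|$ for the support. Let $\cO$ be the bundle of algebras $\cO_Z$, and $\m\subset\cO$ the ideal of the marked point.

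A map $Z\to\C^m$ is an element of $\cO_Z^m$, and being an embedding is an open condition. So the two spaces are locally open subsets of $B\times\cO^m$ and $B\times\m^m$, taken over the smooth stacks of Lemma \ref{res}. An embedded scheme has no automorphisms, and changes of chart act smoothly by Cauchy's formula. Hence both spaces are families over $B$, of fibre dimension $mr$. If $K\subset P$ is $B$-proper then so is $\{Z : |Z|\subset K\}$, because the Hilbert--Chow morphism and the resolutions are proper.

\section{Multiple Point Classes}

\subsection{Definitions}

\begin{defn}
A \emph{triple} $\alpha=(P,E,s)$ over $B$, of codimension $k$, consists of a family $P$ of fibre dimension $m$, a complex vector bundle $E\to P$ of rank $m+k$, and a continuous section $s$ with $B$-proper zero set. A \emph{marking} is a smooth section $\sigma\co B\to P$ with $s\circ\sigma=0$.
\end{defn}

We wish to count the schemes $Z$ on which $s$ vanishes. A continuous section cannot be restricted to a non-reduced scheme, so we approximate it.

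Let $H$ be $P^{[r]}$ or $P^{[r]}_\sigma$, and give $E$ a metric. A \emph{lift} of $E$ is a locally free $\cO$-module $\hat E$ on $H$, with identifications $\hat E_Z\otimes_{\cO_Z}\C_x\cong E_x$ which are continuous in the pair $(Z,x)$, $x\in|Z|$. A section $\hat s$ of $\hat E$ then has \emph{values} $\hat s(Z)(x)\in E_x$. A continuous section $\hat s$ is a \emph{lift} of $s$ if, for some $B$-proper set $K$,
\begin{equation}\label{lift}
|\hat s(Z)(x)-s(x)|<|s(x)|\qquad\text{whenever }x\in|Z|\setminus K.
\end{equation}
In the marked case we also require $\hat s$ to be a section of $\m\hat E$. Every zero $Z$ of a lift has $|Z|\subset K$.

To construct lifts, let $c$ range over the effective $0$-cycles of a fixed degree in fibres of $P$. Call a function $g_c(x)$, defined for $x\in|c|$, \emph{tame} if it has the following property. The points of any $c_0$ have disjoint neighbourhoods $U_i$ such that, for $c$ near $c_0$, the function $g_c$ is constant on each $|c|\cap U_i$, with value continuous in $c$.

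\begin{lem}\label{tame}
Let $P'\to B$ be a submersion and $q\co P\to P'$ a continuous map over $B$. Then $q$ has a tame approximation $q_c$ over $B$, with error less than any given positive continuous function of $c$. If only cycles through a section $\sigma$ are considered, we may arrange that $q_c(\sigma(b))=q(\sigma(b))$.
\end{lem}
\begin{proof}
Suppose first that $P'=B\times\R^D$. Near a cycle with support $\{x_i\}$, use the function equal to $q(x_i)$ on a small neighbourhood of $x_i$. Patch these by a partition of unity on the space of cycles; the result is tame. In the marked case, halve the tolerance and subtract the error at $\sigma(b)$. In general, embed $P'$ in $B\times\R^D$ over $B$ and compose with a fibrewise retraction of a neighbourhood.
\end{proof}

\begin{lem}\label{lifts}
Lifts $(\hat E,\hat s)$ exist, and $\hat s$ may be chosen with values as close to those of $s$ as we please. Any two lifts are homotopic, after an isomorphism of bundles, through sections whose zeros lie in one $B$-proper subset of $H$.
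\end{lem}
\begin{proof}
Let $\kappa_c$ be a close tame approximation to the identity of $P$, and let $c$ be the cycle of $Z$. Put
\[
\hat E_Z=\bigoplus_{x\in|Z|}\cO_{Z,x}\otimes E_{\kappa_c(x)}.
\]
Tameness makes this locally free. Embedding $E$ in a trivial bundle, orthogonal projection identifies $E_{\kappa_c(x)}$ with $E_x$.

Near any $Z_0$ there is a section of $\hat E$ (or $\m\hat E$) with exactly the values of $s$ at $Z_0$. A partition of unity on $H$ then gives $\hat s$ with any prescribed accuracy. So (\ref{lift}) can be achieved for any $B$-proper neighbourhood $K$ of $s^{-1}(0)$, and for two metrics at once.

Given two lifts, choose $K$ whose interior contains the sets used for both. Near $Z_0$ there is a module map $\phi\co\hat E\to\hat E'$ whose values at $Z_0$ are the identity. On a smaller neighbourhood its values are within distance $1$ of the identity, and $\phi\hat s$ satisfies (\ref{lift}). Both conditions are convex, so we can patch to a global $\phi$. It is invertible by Nakayama's lemma, and the segment from $\phi\hat s$ to $\hat s'$ satisfies (\ref{lift}).
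\end{proof}

For a section $\xi$ of a complex bundle $W$, let $e(W,\xi)$ be the pullback by $\xi$ of the Thom class. It is supported on the zeros of $\xi$. The projection $\pi\co H\to B$ is complex-oriented, so it has a Gysin map on classes with $B$-proper support. Using $H=P^{[r]}$ and $H=P^{[r]}_\sigma$ respectively, define
\[
\psi_r(\alpha)=\pi_*e(\hat E,\hat s),\qquad \mu_{r+1}(\alpha)=\pi_*e(\m\hat E,\hat s)\qquad\text{in }MU^{2kr}(B).
\]
These classes are represented by the zero manifolds of transverse perturbations of $\hat s$. By Lemma \ref{lifts} they do not depend on the lift or the metric. We collect them into series
\[
\bpsi(\alpha)=\sum_{r\geq0}\psi_r(\alpha)t^r,\qquad \bmu(\alpha)=\sum_{r\geq0}\mu_{r+1}(\alpha)t^r,
\]
each with constant term $1$.

Lifts can be constructed before resolving, and a resolution preserves the fundamental class in homology. So the images of these classes in integral cohomology do not depend on the choices in Lemma \ref{res}.

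\subsection{Properties}

Let $P'$ be a second family with logarithm $\lambda$, and $q\co P\to P'$ a smooth map over $B$. Choose an open neighbourhood $W\subset P\times_BP'$ of the graph of $q$, whose closure is proper over $P$ and lies in the domain of $\lambda(q(x),y)$. Define
\[
\alpha_q=\bigl(W,\ E\oplus q^*T_{P'},\ s(x)\oplus\lambda(q(x),y)\bigr).
\]
A marking $\sigma$ of $\alpha$ gives the marking $(\sigma,q\sigma)$ of $\alpha_q$. When $P'$ is a vector bundle $G$ and $q=0$, we call this the \emph{stabilisation} $\alpha\oplus G$.

\begin{prop}\label{props}
The series $\bpsi$ and $\bmu$ have the following properties.\\
{\bf (i)} (Naturality) They commute with pullback along smooth maps $B'\to B$. In particular they are invariant under homotopy of triples.\\
{\bf (ii)} (Locality) They are unchanged if $s$ is altered on a $B$-proper set (keeping $s\circ\sigma=0$ in the case of $\bmu$), or if $P$ is replaced by an open neighbourhood of $s^{-1}(0)$. If $s$ has no zeros then $\bpsi=1$.\\
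{\bf (iii)} (Cartan formula) $\bpsi(\alpha\sqcup\alpha')=\bpsi(\alpha)\bpsi(\alpha')$. If the marking lies in $\alpha$, then $\bmu(\alpha\sqcup\alpha')=\bmu(\alpha)\bpsi(\alpha')$.\\
{\bf (iv)} (Stability) $\bpsi(\alpha_q)=\bpsi(\alpha)$ and $\bmu(\alpha_q)=\bmu(\alpha)$.
\end{prop}
\begin{proof}
For {\bf (i)}, the pullback of a lift is a lift. For {\bf (ii)}, a lift of $s$ is also a lift of the altered section, with a larger $K$. The remaining claims follow by excision, on taking $K$ inside the given neighbourhood, or empty. For {\bf (iii)}, Lemma \ref{res} gives
\[
(P\sqcup P')^{[r]}=\coprod_{a+b=r}P^{[a]}\times_BP'^{[b]},\qquad
(P\sqcup P')_\sigma^{[r]}=\coprod_{a+b=r}P_\sigma^{[a]}\times_BP'^{[b]},
\]
and a direct sum of lifts is a lift.

For {\bf (iv)}, take a tame approximation $q_c$ as in Lemma \ref{tame}. For $Z\in W^{[r]}$ let $c$ be the image in $P$ of its cycle. Lift $q^*T_{P'}$ by
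\[
\hat T_Z=\bigoplus_{(x,y)\in|Z|}\cO_{Z,(x,y)}\otimes (T_{P'})_{q_c(x)},
\]
and let $\hat\lambda(Z)$ be the restriction to $Z$ of the holomorphic germs $\lambda(q_c(x),-)$. Also choose a lift $\hat E$ of the pullback of $E$ to $W$, and a section $\hat s$ with values close to those of $s$. Since $\overline W$ is proper over $P$, we can make the approximations close enough for $\hat s\oplus\hat\lambda$ to satisfy (\ref{lift}), and for the graph of $q_c$ to lie in $W$.

Let $W_0\subset W^{[r]}$ be the open set of those $Z$ which project isomorphically to a subscheme $Z_1$ of $P$. Then $W_0\to P^{[r]}$ is a family, whose fibre over $Z_1$ is an open set of maps $Z_1\to P'_b$. Now $\hat\lambda(Z)=0$ exactly when $Z$ lies in the graph of the locally constant map $q_c$. So the zeros of $\hat\lambda$ form a continuous section of this family, and near that section $\hat\lambda$ is a holomorphic chart on each fibre. Hence the Gysin map of $W_0\to P^{[r]}$ sends $e(\hat T,\hat\lambda)$ to $1$. Along the section, $(\hat E,\hat s)$ is a lift for $\alpha$, and the projection formula gives the result.

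In the marked case we have $q_c\sigma=q\sigma$. The same argument applies to maps $Z_1\to P'_b$ preserving the marked point, with $\m$ in place of $\cO$.
\end{proof}

\section{Relations to Maps and Cobordism Operations}

\subsection{Complex-oriented maps}

A complex orientation of $f\co M\to N$ is a stable complex structure on $\nu_f=f^*TN-TM$. Quillen \cite{Qu} showed that $MU^{2k}(N)$ is the group of cobordism classes of proper complex-oriented maps to $N$ of real codimension $2k$, with induced maps given by transverse pullback.

A \emph{presentation} of such a map is a triple $\alpha$ over $N$ in which $s$ is smooth and transverse to zero, the zero set is identified with $M$ over $N$, and $\nu_f=E-T_P$ is the given orientation. One exists: take a tubular neighbourhood of an embedding of $M$ in $N\times\C^m$ over $N$. The pullback $f^*\alpha$ is a triple over $M$, marked by the inclusion of $M$ in $P$. Put
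\[
\psi_r(f)=\psi_r(\alpha)\in MU^{2kr}(N),\qquad \mu_{r+1}(f)=\mu_{r+1}(f^*\alpha)\in MU^{2kr}(M).
\]

\begin{prop}\label{ops}
These classes do not depend on the presentation. Moreover $\psi_r(f)=\Psi_r[f]$ for natural operations $\Psi_r\co MU^{2k}(N)\to MU^{2kr}(N)$, which satisfy $\Psi_r(x+y)=\sum_{i=0}^r\Psi_i(x)\Psi_{r-i}(y)$.
\end{prop}
\begin{proof}
Let $\alpha$ and $\alpha'$ be presentations. After shrinking, the identity of $M$ extends to maps $q\co P\to P'$ and $q'\co P'\to P$ over $N$. Then $\alpha_q$ and $\alpha'_{q'}$ have the same zero set $M\subset P\times_NP'$. They give complex structures on its normal bundle, and these become homotopic after stabilisation because both define the orientation of $f$. In a small tubular neighbourhood each section is homotopic to its linearisation, through sections with zero set $M$. So the classes agree by {\bf (i)}, {\bf (ii)} and {\bf (iv)} of Proposition \ref{props}.

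A presentation pulls back to a presentation along any map transverse to $f$. This gives naturality and, applied to a cobordism over $N\times\R$, cobordism invariance. The last formula is {\bf (iii)}.
\end{proof}

\subsection{Examples}\label{examples}

{\bf (i)} Let $f$ be a self-transverse immersion of a closed manifold, with complex normal bundle $\nu$. Extend $f$ to a local diffeomorphism $P\to N$ from a small open disc bundle of $\nu$. Let $E$ be the pullback of $\nu$, and $s$ its tautological section. Then $P^{[r]}$ consists of the $r$-element subsets of fibres, and $\hat s(Z)=(s(x))_{x\in Z}$ is a lift. It is transverse to zero by self-transversality. Its zero set is $\Delta_r(f)$, or $\widetilde\Delta_{r+1}(f)$ in the marked case. So our classes are those of \cite{EG}.

In particular, the complex cobordism class of the unordered manifold $\Delta_r(f)\to N$ is determined by that of $f$. This is close in spirit to Vishik's symmetric operations \cite{Vi} when $r=2$, and to Kashiwabara's description of $BP^*(QX)$ by unstable operations \cite{Kas}.

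{\bf (ii)} Let $f$ be any proper holomorphic map. Let $P\subset N\times M$ be a neighbourhood of its graph, $E$ the pullback of $TN$, and $s(y,x)=\lambda(y,f(x))$ for a logarithm $\lambda$ of $N$. This section is holomorphic in $x$, so $s|_Z\in\cO_Z\otimes T_yN$ is a lift. It vanishes exactly when $Z$ is a subscheme of $f^{-1}(y)$. The images $n_r$ and $m_r$ of our classes in integral cohomology are thus unordered analogues of the multiple point classes of \cite{Oh}.

Suppose that $k\geq1$ and that $f$ is generic, in the following sense: among smoothable subschemes of its fibres, the reduced ones along which $f$ is a self-transverse immersion are dense. Then, before resolving, the zero set has the expected dimension and is cut out transversally at its general points. So $n_r$ and $m_r$ are dual to the closures of the $r$-fold point sets in $N$ and $M$.

\section{Herbert's Theorem for Singular Maps}

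The idea is to push all the zeros of $s$ away from the marked point, and then to put back one isolated zero there.

\subsection{Proofs}

Let $V$ and $F$ be complex vector bundles over $B$, and $v$ a nowhere zero section of $F$. Give $V$ a metric, and consider the triple
\[
\beta(V,F,v)=\bigl(V,\ F,\ z\mapsto|z|\,v\bigr),
\]
marked by the zero section. Its classes do not depend on the metric, by Proposition \ref{props}{\bf (ii)}. Its section agrees outside the unit disc bundle with the nowhere zero section $\max(|z|,1)v$, so
\begin{equation}\label{null}
\bpsi(\beta(V,F,v))=1 .
\end{equation}

\begin{prop}\label{push}
Let $\alpha$ be marked by $\sigma$, and put $V=\sigma^*T_P$ and $F=\sigma^*E$. If $v$ is a nowhere zero section of $F$, then
\[
\bmu(\alpha)=\bmu(\beta(V,F,v))\,\bpsi(\alpha).
\]
\end{prop}
\begin{proof}
A logarithm identifies a neighbourhood of $\sigma(B)$ with a neighbourhood of the zero section in $V$, as families. Scale the metric so that this contains the set $|z|\leq2$, and identify $E$ there with the pullback of $F$.

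Choose a continuous section $s'$ equal to $v$ on $|z|\leq1$ and to $s$ outside $|z|<2$. Let $\chi$ be $|z|$ on the unit disc bundle and $1$ elsewhere. The section $\chi s'$ vanishes along $\sigma$ and agrees with $s$ outside a $B$-proper set. Its zeros lie in the disjoint union of the open disc bundle $U=\{|z|<1\}$ and the complement $U'$ of the closed one. All zeros of $s'$ lie in $U'$. By Proposition \ref{props},
\begin{align*}
\bmu(\alpha)&=\bmu(U\sqcup U',E,\chi s') &&\text{by {\bf (ii)}}\\
&=\bmu(U,F,|z|v)\,\bpsi(U',E,s') &&\text{by {\bf (iii)}}\\
&=\bmu(\beta(V,F,v))\,\bpsi(\alpha) &&\text{by {\bf (ii)}}.\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{main}
For each integer $k$ there are classes $\rho_j\in MU^{2kj}(BU)$, with $\rho_0=1$, such that every proper complex-oriented map $f\co M\to N$ of real codimension $2k$ satisfies
\[
f^*\psi_r(f)=\sum_{j=0}^r\rho_j(\nu_f)\cup\mu_{r+1-j}(f)\in MU^{2kr}(M)
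\]
for all $r$. If $\nu$ is a complex vector bundle of rank $k$, then $\rho_1(\nu)=e(\nu)$ and $\rho_j(\nu)=0$ for $j\geq2$.
\end{thm}
\begin{proof}
Apply Proposition \ref{push} to $\beta(V,F,v)\oplus G$, using any nowhere zero section $v'$ of $F\oplus G$. By (\ref{null}) and Proposition \ref{props}{\bf (iv)},
\[
\bmu(\beta(V,F,v))=\bmu(\beta(V\oplus G,F\oplus G,v')).
\]
Hence, for any pair $(V,F)$, the series
\begin{equation}\label{R}
\sum_{j\geq0}R_j(F-V)\,t^j:=\bmu\bigl(\beta(V\oplus\C,F\oplus\C,1)\bigr)
\end{equation}
depends only on the stable class of $F-V$. It is natural, so evaluation on Grassmannians gives classes $R_j\in MU^{2kj}(BU)$, with $R_0=1$. Define the $\rho_j$ by $\sum\rho_jt^j=(\sum R_jt^j)^{-1}$.

Now let $\alpha$ be any marked triple. Proposition \ref{push} applies to $\alpha\oplus\C$, and gives
\begin{equation}\label{general}
\bpsi(\alpha)=\Bigl(\sum_j\rho_j(\sigma^*E-\sigma^*T_P)\,t^j\Bigr)\bmu(\alpha).
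\end{equation}
Take $\alpha$ to be the pullback to $M$ of a presentation of $f$. The left side is then $\sum f^*\psi_r(f)t^r$ by naturality, and the formula follows.

For the last claim, apply (\ref{general}) to $(B,\nu,0)$, with $B\to B$ the identity. Its fibres are single points, so $\bpsi=1+e(\nu)t$ and $\bmu=1$.
\end{proof}

By Example (i) of \S\ref{examples}, this contains the complex cobordism formula of \cite{EG}. It passes to $K$-theory and every other complex-oriented theory. In ordinary cohomology we obtain the following.

\begin{cor}\label{holo}
For each $k$ there are integer polynomials $R_j$ in the Chern classes such that every proper holomorphic map $f\co M\to N$ of complex codimension $k$ satisfies
\[
m_{r+1}=\sum_{j=0}^rR_j(\nu_f)\cup f^*n_{r-j}\in H^{2kr}(M;\Z).
\]
\end{cor}

\subsection{Real maps}\label{secreal}

Call a triple \emph{Real} if $P$ has a fibrewise antiholomorphic involution over $B$, covered by a conjugate-linear involution of $E$, and $s$ is equivariant. Markings are required to be fixed. The resolutions are defined over $\R$, so $P^{[r]}$ and $P_\sigma^{[r]}$ inherit such involutions. Their fixed sets submerse onto $B$ with real fibre dimension $mr$. Restrict an equivariant lift to these fixed sets, and take the Euler class of the real part of the bundle. This defines classes $\psi_r,\mu_{r+1}\in MO^{kr}(B)$.

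A \emph{Real presentation} of a proper smooth map $f\co M\to N$ of real codimension $k$ is a Real triple over $N$ whose section, restricted to the fixed set, is smooth and transverse to zero with zero set $M$. It defines $\psi_r(f)$ and $\mu_{r+1}(f)$ as before.

\begin{thm}\label{real}
There are classes $\rho_j\in MO^{kj}(BO)$ such that (\ref{intro}) holds in $MO^{kr}(M)$ for every map with a Real presentation. On a real vector bundle of rank $k$, the class $\rho_1$ is the Euler class and $\rho_j=0$ for $j\geq2$.
\end{thm}
\begin{proof}
Choose all metrics, neighbourhoods and embeddings in trivial bundles equivariantly. The logarithms and the approximations in Lemmas \ref{tame} and \ref{lifts} are subject to convex conditions, so averaging makes them equivariant. The product decompositions and fibrewise charts in the proof of Proposition \ref{props} then restrict to the fixed sets, which proves its Real form. In Proposition \ref{push} take $v$ real and $s'$ equivariant; the function $\chi$ is invariant. Real bundles over $B$ are complexifications of real bundles, so (\ref{R}) now defines classes in $MO^*(BO)$. The rest of the proof of Theorem \ref{main} is unchanged.
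\end{proof}

\noindent{\bf Examples}

{\bf (i)} Every self-transverse immersion of a closed manifold has a Real presentation. Take the disc bundle of \S\ref{examples} with the trivial involution, and $E=\nu\otimes\C$. We recover the unoriented cobordism formula of \cite{EG}, and hence Herbert's theorem.

{\bf (ii)} Suppose a proper holomorphic map commutes with antiholomorphic involutions. Its graph, restricted to the real points of the target, is a Real presentation of the map of real points. Here the classes count all real subschemes of fibres, including those containing conjugate pairs.

\medskip
\noindent{\bf Remark.} Some extra structure is necessary, and an ordinary orientation is not enough. For $k\geq1$ let $w\co S^k\imm S^{2k}$ be Whitney's immersion with one double point, and consider
\[
(w\times1)\sqcup\text{inclusion}\co\ (S^k\times S^k)\sqcup S^{2k}\imm S^{2k}\times S^k.
\]
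Its classes $n_2$ and $m_3$ are non-zero mod $2$. Both become zero when $w$ is replaced by a standard embedding, which is homotopic to it. So these classes have no homotopy invariant extension to all maps of oriented manifolds.

\section{The Coefficients}

In this section we work in integral cohomology. Comparing Corollary \ref{holo} with \cite{Ka} and \cite{MR}, the class $j!\,R_j$ is Kazarian's residual polynomial for $(j+1)$-fold points.

\subsection{An integral formula}

For a bundle $V$ of rank $m$, let $\pi\co\cH_j\to B$ be the bundle of smoothable subschemes of length $j+1$ containing the origin in the fibres of $V$. Its fibres are varieties of dimension $jm$, resolved by those of $V_0^{[j]}$. The trace of multiplication defines a section $\tr$ of $\m^*$, namely
\[
\tr(a)=\sum_{x\in|Z|}(\dim\cO_{Z,x})\,a(x).
\]
It vanishes exactly on the \emph{punctual locus}, where $|Z|=\{0\}$.

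\begin{prop}\label{trace}
If $F$ has rank $m+k-1$, then
\[
R_j(F\oplus\C-V)=(-1)^j\,\pi_*\bigl(e(\m^*,\tr)\cup e(\m\otimes F)\bigr).
\]
\end{prop}
\begin{proof}
The left side is $\mu_{j+1}(\beta(V,F\oplus\C,1))$. As a lift take the section $(0,a)$ of $(\m\otimes F)\oplus\m$, where the values of $a$ are within $1/(2j+2)$ of $|z|$. If $|Z|$ is not contained in the unit disc then $\tr(a)$ has positive real part. A metric on $\m$ turns $a$ into a section $a^\flat$ of $\m^*$. At such $Z$, each convex combination of $a^\flat$ and $\tr$ takes a value with positive real part on $a$, and so is non-zero. Thus $e(\m^*,a^\flat)=e(\m^*,\tr)$ as classes with $B$-proper support. The identification $\m\cong\m^*$ is conjugate-linear and $\m$ has rank $j$, which gives the sign.
\end{proof}

\subsection{Rim\'anyi's conjecture}

Let $k\geq1$. The punctual schemes isomorphic to $\operatorname{Spec}\C[z]/(z^{j+1})$ are called \emph{curvilinear}. They form an irreducible open subset of the punctual locus, of dimension $j(m-1)$ in each fibre. Let $C_j$ be its closure. The Thom polynomial $\Tp_j$ of the Morin singularity $A_j$ in codimension $k-1$ is given by
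\begin{equation}\label{Tp}
\Tp_j(F-V)=\int_{C_j}e(\m\otimes F),
\end{equation}
because the pairs consisting of $Z\in C_j$ and a jet $V\to F$ vanishing on $Z$ map birationally to the closure of the $A_j$ locus (see \cite{BS1}). Rim\'anyi's conjecture is that $R_j=(-1)^j\Tp_j$. The factor $e(\m\otimes F)$ in Proposition \ref{trace} explains the shift from $k$ to $k-1$.

To test the conjecture we need one family of smoothable schemes. Smoothability in length $9$ is studied in \cite{GKS}; we prove directly what we use. Let $\mathcal U$ be the open set of schemes $Z\subset\C^4$ in $\cH_8$ such that polynomials of degree $\leq1$ inject into $\cO_Z$ and polynomials of degree $\leq2$ surject onto it. The polynomials of degree $\leq2$ vanishing on such a $Z$ form a space of dimension $6$, and their quadratic parts form a $6$-dimensional space $\tau(Z)$ of quadratic forms. The Grassmannian of such spaces has dimension $24$.

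\begin{lem}\label{dom}
The map $\tau$ from $\mathcal U$ to this Grassmannian is dominant.
\end{lem}
\begin{proof}
Translation does not change $\tau$, so we may ignore the condition that $Z$ contains the origin. Use coordinates $x_3,x_4,x_5,x_6$, and give $x_i$ weight $i\in\Z/9$. Let $\Gamma$ consist of the nine points $p_\omega=(\omega^3,\omega^4,\omega^5,\omega^6)$ with $\omega^9=1$. The monomials of degree $\leq1$ have the distinct weights $S=\{0,3,4,5,6\}$, and those of degree $\leq2$ have all nine weights. So $\tau$ is defined at $\Gamma$. The space $I$ of polynomials of degree $\leq2$ vanishing on $\Gamma$ has the following basis, with weights as subscripts:
\begin{align*}
b_0&=1-x_3x_6, & b_3&=x_6^2-x_3, & b_6&=x_3^2-x_6,\\
b_0'&=x_4x_5-x_3x_6, & b_8&=x_4^2-x_3x_5, & b_1&=x_5^2-x_4x_6 .
\end{align*}
Their gradients at $p_1=(1,1,1,1)$ span $\C^4$. The elements of $I$ with zero gradient there are the combinations of $b_0+b_3+b_6$ and $b_8+b_1-b_0'$.

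The tangent space of the Grassmannian at $\tau(\Gamma)$ is $\operatorname{Hom}(I,\C^\Gamma/\text{affine functions})$. Moving each $p_\omega$ with velocity $u_\omega$ gives the homomorphism $h\mapsto(-dh_{p_\omega}(u_\omega))_\omega$. A covector annihilating the image of $d\tau$ is therefore a collection of elements $h_\omega\in I$ with
\[
dh_\omega=0\text{ at }p_\omega,\qquad \sum_\omega\omega^sh_\omega=0\quad\text{for }s\in S.
\]
The ninth roots of unity act on the space of these collections. If it is non-zero it contains an eigenvector, which has the form $h_\omega=\sum_i\omega^{c-i}h^{(i)}$, where $h^{(i)}$ is the weight $i$ part of $h_1\neq0$. The second condition says that $h^{(i)}=0$ for $i\in c+S$. So the weights of $h_1$ lie in a translate of $\{7,8,1,2\}$. By the first condition they include $\{0,3,6\}$ or $\{8,0,1\}$. Neither set lies in such a translate, so $d\tau$ is onto at $\Gamma$.
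\end{proof}

\begin{thm}\label{rim}
The identity $R_j=(-1)^j\Tp_j$ holds for all $j\leq7$ and $k\geq1$. It fails for $j=8$ and every $k\geq3$.
\end{thm}
\begin{proof}
Take $B$ to be a product of Grassmannians. The class $e(\m^*,\tr)\cap[\cH_j]$ is a cycle class on the punctual locus, of relative dimension $j(m-1)$. Near a curvilinear scheme on which $z_1$ is a coordinate, $\cH_j$ parametrises the schemes
\[
z_1^{j+1}+a_1z_1^j+\cdots+a_jz_1=0,\qquad z_i=h_i(z_1)\quad(i\geq2),
\]
with $\deg h_i\leq j$ and $h_i(0)=0$. The components of $\tr$ are the first $j$ power sums of the roots, so Newton's identities show that $\tr$ is transverse to zero there. By Proposition \ref{trace} and (\ref{Tp}), the identity therefore holds whenever the non-curvilinear part of the punctual locus has dimension less than $j(m-1)$.

Consider the local algebras with a given Hilbert function $(1,a,\ldots)$, where $a\geq2$. If their locus in $\C^a$ has dimension $d$, then their locus in $\C^m$ has dimension $d+j(m-a)$. So we need $d<j(a-1)$ for the smoothable ones. For $a=2$ this follows from Brian\c{c}on's theorem \cite{Br} that the punctual Hilbert scheme of the plane is irreducible of dimension $j$. For $a\geq3$ and length at most $8$ the dimensions are tabulated in \cite[\S4]{CEVV}. They all satisfy $d<j(a-1)$, except for the Hilbert function $(1,4,3)$, where $d=21=j(a-1)$. In that case the smoothable algebras form a divisor \cite[Theorem 1.3]{CEVV}. This proves the first claim.

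Now let $j=8$ and $k=3$. Let $L$ be the Hopf bundle over a large projective space, with $u=c_1(L)$. Take $V=L^{\oplus4}$ and $F=(L^{\otimes2})^{\oplus6}$, so that we are computing $\C^*$-equivariantly on $\C^4$. Choose a general space $Q$ of quadratic forms, with basis $g=(g_1,\ldots,g_6)$. It has three properties.
\begin{enumerate}
\item[(a)] $Q$ generates all cubic forms. This is an open condition, and it holds for $z_1^2,\ldots,z_4^2,z_1z_2,z_3z_4$. So $Z_Q=\{g=0\}$ has length $9$ and Hilbert function $(1,4,4)$.
\item[(b)] $Z_Q\notin C_8$. The schemes $Z_Q$ form a $24$-dimensional family and are not curvilinear, while the boundary of the curvilinear locus has dimension less than $8\cdot3=24$. (Dimension counts of this kind go back to Iarrobino \cite{Ia}.)
\item[(c)] $\tau^{-1}(Q)$ is non-empty of pure dimension $32-24=8$, by Lemma \ref{dom}. Shrinking one of its members to the origin shows that $Z_Q\in\cH_8$.
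\end{enumerate}
The equivariant section $g|_Z$ of $\m\otimes F$ vanishes only at $Z=Z_Q$. By (b) and (\ref{Tp}),
\[
\Tp_8(F-V)=0.
\]

The Euler class of $\m^*\oplus(\m\otimes F)$ may be localised by $(\tr,0)$ or by $(0,g)$. The results agree, since the segment joining these sections has compact zero set in each fibre. At $Z_Q$ the bundle $\m^*$ has four weights $1$ and four weights $2$. Proposition \ref{trace} thus gives
\[
R_8(F\oplus\C-V)=16u^8\cdot\pi_*e(\m\otimes F,g).
\]
To compute the last factor, let $\Lambda=\operatorname{Hom}(\C^4,\C^6)$, on which $\C^*$ acts with weight $1$. Consider the section $(Z,\ell)\mapsto(g-\ell)|_Z$ over $\cH_8\times\Lambda$. The leading forms of the ideal $(g-\ell)$ include $Q$, so the scheme $\{g=\ell\}$ has length at most $9$. At a zero of the section it must therefore equal $Z$, and then $Z\in\tau^{-1}(Q)$. Conversely, each $Z\in\tau^{-1}(Q)$ arises from a unique $\ell$.

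By (c), the zero set is non-empty and has the expected dimension $32+24-48=8$. So the localised Euler class is a positive cycle on it \cite[Proposition 14.1]{Fu}. The zero set maps injectively to $\Lambda$. It also maps properly, since the solutions of $g=\ell$ stay bounded when $\ell$ does. The image cycle is a non-zero effective cone of codimension $16$, whose equivariant class is $\delta u^{16}$, where $\delta>0$ is its degree. Restricting to $\ell=0$, we obtain
\[
R_8(F\oplus\C-V)=16\,\delta\,u^{24}\neq0 .
\]

For $k>3$, add $k-3$ copies of $L^{\otimes3}$ to $F$. Then $\Tp_8$ still vanishes, while $R_8$ is multiplied by $(16u^8)^{k-3}$.
\end{proof}

\noindent{\bf Remarks.}

{\bf (i)} The known Thom polynomials of $A_1$ and $A_2$ (see \cite{MR}) give, for $k\geq1$,
\[
\rho_1=c_k,\qquad \rho_2=-\sum_{i=1}^k2^{i-1}c_{k-i}c_{k+i}.
\]
So the first correction to Herbert's formula involves only Chern classes of degree greater than $k$ in each term, as it must.

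{\bf (ii)} Theorem \ref{rim} contradicts \cite[Theorem 1.2]{BS2}. The argument there uses the claim that the multiple point space of a generic map meets the punctual locus only in its curvilinear component. A stable unfolding of $(g,0)\co\C^4\to\C^7$ has $Z_Q$ as a fibre, and $Z_Q$ is smoothable but lies outside that component.

{\bf (iii)} Proposition \ref{trace} determines every $R_j$, but we have not evaluated it in closed form for $j\geq8$.

\end{document}
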